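\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{notation}{Notation}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\HH}{\widehat{H}}
\newcommand{\WW}{\widehat{W}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\mb}{\bar m}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\tr}{\operatorname{Tr}}
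\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\nb}[1]{\|#1\|_{\mathcal{B}}}
\newcommand{\nl}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\head}[1]{\begin{center}\textsc{#1}\end{center}}

\title{\textbf{The positronium in no-photon quantum electrodynamics,\\ beyond the mean-field approximation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the many-body Hamiltonian of quantum electrodynamics without photons, with a lattice cut-off. Pair creation and the unscreened Coulomb interaction are kept in full. For every cut-off and every sufficiently small fixed coupling, we prove that the positronium exists. At small total momentum, the neutral spectrum below the energy of a dressed electron and a dressed positron is discrete, and in the large-volume limit it has infinitely many levels, which accumulate at this threshold. All bounds are uniform in the volume. As the coupling tends to zero, the binding energies obey Bohr's formula, with multiplicities $4n^2$.
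\end{abstract}

\tableofcontents

\section{Introduction and main results}

\head{The Dirac operator}

We set $\hbar$ and the speed of light to $1$. The ultraviolet cut-off is a lattice, whose spacing is our unit of length. The bare mass $m>0$ is thus measured in units of the cut-off. It is fixed throughout, and may be as small as one wishes.

Space is the torus $\T=(\mathbb{Z}/L\mathbb{Z})^3$, $L\ge3$, with its graph distance. Momenta belong to $\T^*=\frac{2\pi}{L}\T$, with the Euclidean distance modulo $2\pi$. Let $\hh=\ell^2(\T,\mathbb{C}^2)$ and $\Delta(p)=\sum_{j=1}^3 2(1-\cos p_j)$. Wilson's Dirac operator \cite{Wi} acts on $\hh\oplus\hh$ by
\[
D=\begin{pmatrix}M&K\\K&-M\end{pmatrix},\qquad M=m+\tfrac12\Delta(p),\qquad K=\sum_{j=1}^3\sigma_j\sin p_j,
\]
where the $\sigma_j$ are the Pauli matrices. Its eigenvalues are $\pm\omega(p)$, with $\omega=\sqrt{M^2+K^2}$. We have $\omega(p)\ge m+c|p|^2$ for some $c>0$, and
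\[
\omega(p)=m+\frac{|p|^2}{2m_*}+O(|p|^4),\qquad m_*=\frac{m}{1+m}.
\]

\head{The no-photon Hamiltonian}

On the fermionic Fock space over $\hh\oplus\hh$, let $\rho_x=\sum_{a=1}^4\psi^*_{x,a}\psi_{x,a}-2$ be the charge at $x$. We consider
\begin{equation}\label{H}
H=\dG(D)+\frac{\alpha}{2}\sum_{x,y\in\T}W(x-y)\rho_x\rho_y,\qquad W(x)=\frac1{L^3}\sum_{k\in\T^*}\WW(k)e^{ik\cdot x},
\end{equation}
where $\WW(k)=4\pi/\Delta(k)$ for $k\neq0$, and $\WW(0)=0$. This is the lattice form of the Hamiltonian of QED in Coulomb gauge, with the transverse photons removed.

The operator $H$ conserves the momentum and the charge $q=\sum_x\rho_x$, but not the number of pairs. We write $\cF_q$ for the charge sectors, $E_0$ for the lowest eigenvalue of $H$ in $\cF_0$, and $\HH=H-E_0$. For small $\alpha$ we shall see that $E_0$ is simple. Its normalized eigenvector $\Psi_0$ is the \emph{vacuum}, and has momentum zero. Charge conjugation preserves $H$ and exchanges $\cF_1$ and $\cF_{-1}$.

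\head{Positronium}

Restricting the no-photon Hamiltonian to Hartree-Fock states leads to the Bogoliubov-Dirac-Fock (BDF) model \cite{CI,HLSo,HLS}. In that model, with a sharp momentum cut-off and at weak coupling, Sok constructed the ortho-positronium \cite{Sok1} and the para-positronium \cite{Sok2} as critical points of the energy. The binding energy found in \cite{Sok1} is $|E_{\mathrm{CP}}|\alpha^2$ times the kinetic mass, to leading order, where $E_{\mathrm{CP}}\approx-0.1085$ is the Choquard-Pekar energy \cite{Mi}. The observed coefficient is $1/4$.

This leaves open whether the many-body Hamiltonian itself has a positronium. Such a state is an excited state of the neutral sector, and it lies only about $\alpha^2$ below a threshold that has to be defined by the interacting theory. The vacuum contains a positive density of virtual pairs, so the interaction is not small in norm when $L\to\infty$.

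Bound states of quantum fields have been constructed for $P(\varphi)_2$ models \cite{SZ,DE} and for lattice QCD at strong coupling \cite{FFO}. For weakly interacting lattice systems, see \cite{DRS,Ha,Ko} on the stability of the gap and \cite{Ya} on quasi-particles. All these works use a summable decay of the interaction. This fails in \eqref{H}, even between two neutral pairs.

\head{Thresholds and bound states}

Let $\cE(p)$ be the lowest eigenvalue of $\HH$ in $\cF_1$ at momentum $p$. It is an even function, which gives the energy of a dressed electron or positron. The physical mass and the two-particle threshold at total momentum $P$ are
\[
m_e=\min_p\cE(p),\qquad \Sigma(P)=\min_{p-q=P}\big(\cE(p)+\cE(q)\big).
\]
Put $\cX_1=\cF_1$ and $\cX_2=\cF_0\cap\Psi_0^\perp$. Let $e_1(P)\le e_2(P)\le\cdots$ be the eigenvalues of $\HH$ in $\cX_2$ at momentum $P$, repeated according to multiplicity and completed by $+\infty$. The \emph{binding energies} are
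\[
b_j(P)=\Sigma(P)-e_j(P).
\]

Our first theorem concerns a fixed coupling.

\begin{theorem}\label{main}
For every $m>0$ there exist $\alpha_0,P_0>0$ such that the following holds for each $0<\alpha\le\alpha_0$.
\begin{enumerate}
\item For every $j\ge1$ there exist $\epsilon_j>0$ and $L_j$ such that $b_j(P)\ge\epsilon_j$ for all $L\ge L_j$ and $|P|\le P_0$.
\item For every $\epsilon>0$ there exists $N$ such that $b_j(P)<\epsilon$ for all $j>N$, all $L$ and all $|P|\le P_0$.
\end{enumerate}
\end{theorem}

Thus there are infinitely many bound states in the large-volume limit, and they accumulate exactly at the physical threshold. These are the counterparts, with pair creation, of the Zhislin and HVZ theorems \cite{RS}.

\begin{theorem}\label{bohr}
Let $n_1\le n_2\le\cdots$ be the sequence in which each integer $n\ge1$ occurs $4n^2$ times. Fix $m>0$, $j\ge1$ and $R>0$. As $\alpha\to0$ and $\alpha L\to\infty$, uniformly for $|P|\le R\alpha$,
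\[
b_j(P)=\frac{m_*\alpha^2}{4n_j^2}+o(\alpha^2),\qquad \Sigma(P)=2m_e+\frac{|P|^2}{4m_*}+o(\alpha^2).
\]
In the same limit, the spectral gap of $H$ in $\cF_0$ is $2m_e-\frac14m_*\alpha^2+o(\alpha^2)$.
\end{theorem}

There is no upper restriction on $L$. Both theorems rest on the fact that the low-energy spectrum contains nothing but single particles and single pairs. Let $\cH$ be the space of matrices on $\hh$ with the Hilbert-Schmidt norm. Define $V_1:\hh\to\cX_1$ and $V_2:\cH\to\cX_2$ by
\[
V_1u=(u,0)\wedge\Psi_0,\qquad V_2A=\big(1-|\Psi_0\rangle\langle\Psi_0|\big)\,\dG\begin{pmatrix}0&A\\0&0\end{pmatrix}\Psi_0 .
\]

\begin{theorem}\label{compl}
Let $2m\le\lambda_1<3m$ and $3m\le\lambda_2<4m$. There exist $\alpha_0,c,C>0$ such that, for $\alpha\le\alpha_0$ and every $L$, the eigenvalue $E_0$ is simple in $\cF_0$ and
\begin{equation}\label{eqcompl}
\|V_k^*\Phi\|\ge c\|\Phi\|\qquad\text{for all }\Phi\in\mathbf 1(\HH\le\lambda_k)\cX_k,\quad k=1,2.
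\end{equation}
If $\cE(p)\le\lambda_1$, then $\cE(p)$ has multiplicity two, it is the only eigenvalue not exceeding $\lambda_1$ in $\cF_1$ at momentum $p$, and $|\cE(p)-\omega(p)|\le C\alpha^{1/4}$. This is the case whenever $\omega(p)\le\lambda_1-C\alpha^{1/4}$.
\end{theorem}

\begin{remark}\label{ortho}
At $P=0$, in the limit of Theorem \ref{bohr}, the four lowest states form a singlet and a triplet of the rotation group of the cube. They are the para-positronium and the ortho-positronium.
\end{remark}

\begin{remark}
The constant $\alpha_0$ depends on the cut-off. We use a lattice, and not the sharp cut-off of \cite{Sok1}, because the proof needs local gauge invariance. We prove bounds that are uniform in $L$, and do not construct the infinite-volume representation. The hyperfine splitting is below our precision, and annihilation into photons is absent from the model.
\end{remark}

\head{Remarks and notations about the proof}

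We write $e^{-tH}$ as an average over a random evolution of Slater determinants, as in auxiliary-field Monte Carlo \cite{BSS,ZCG}. This evolution is a contracting Riccati flow (compare \cite{Bo}). Its decay does not depend on the auxiliary field, as in the bound of Vafa and Witten \cite{VW}, and it is localized by the method of Combes and Thomas \cite{CT}. The resulting measure is log-concave. The Brascamp-Lieb inequality \cite{BL} then replaces cluster expansions, as it does for gradient fields \cite{NS}. Theorem \ref{compl} comes from a two-norm inequality of Lasota-Yorke type \cite{LY}. Reading energies from correlation matrices at two different times is an idea from lattice gauge theory \cite{LW}.

\begin{notation}
We fix $0.999\,m\le\mb<m'<m$ with $3\mb>\lambda_1$ and $4\mb>\lambda_2$. The letters $C,c$ denote positive constants independent of $\alpha$, $L$ and time, while $C_L$ may depend on everything except time. The coupling $\alpha$ is always small. Powers of $1+t$ and factors $e^{C\alpha t}$ are absorbed by replacing $e^{-m't}$ by $e^{-\mb t}$. For matrices, $\|\cdot\|$ is the Hilbert-Schmidt norm and $\nb{\cdot}$ is the operator norm.
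\end{notation}

\section{Description of the model}

The three propositions of this section are proved in Section \ref{proofs}.

\subsection{The flow on Slater determinants}

Let $\cG$ be the space of real functions on $\T$ with zero sum, normed by $\|\varphi\|_\cG^2=\langle\varphi,\Delta\varphi\rangle/4\pi$. If $(g_l)$ is an orthonormal basis of $\cG$, then
\[
W(x-y)=\sum_lg_l(x)g_l(y),\qquad H=\dG(D)+\frac\alpha2\sum_l\dG(g_l)^2 .
\]
To a matrix $Z$ on $\hh$ we associate $\Omega_Z=\bigwedge_i(Ze_i,e_i)\in\cF_0$, where $(e_i)$ is the canonical basis. Given a Hermitian $Z_0=Z$ and a continuous path $\theta:\mathbb{R}_+\to\cG$ with $\theta_0=0$, we solve
\begin{equation}\label{flow}
\begin{aligned}
\dot Z_t&=-MZ_t-Z_tM-K+Z_tKZ_t+i[\dot\theta_t,Z_t],\\
\partial_tU_{t,s}&=(-M+Z_tK+i\dot\theta_t)U_{t,s},\qquad U_{s,s}=1 .
\end{aligned}
\end{equation}
This means that $e^{-i\theta_t}Z_te^{i\theta_t}$ and $e^{-i\theta_t}U_{t,s}$ solve the equations without $\dot\theta$, with $M$ and $K$ replaced by $e^{-i\theta_t}Me^{i\theta_t}$ and $e^{-i\theta_t}Ke^{i\theta_t}$. We set
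\[
U_t=U_{t,0},\quad S_t=\int_0^t\tr(M-KZ_s)\,ds,\quad Y_t^\tau=-\int_t^\tau U_{s,t}^*KU_{s,t}\,ds,\quad Y_t=Y_t^\infty,
\]
and $G_t=(1-Z_tY_t)U_t$.

\begin{notation}
With $c_1>0$ given by Proposition \ref{pflow}, we put
\[
\|X\|_\pm=\big\|e^{\pm c_1|x-y|/2}X(x,y)\big\|,\qquad \nl{X}=\sum_{z\in\T}e^{c_1|z|}\sup|X(x+z,x)| .
\]
The supremum is over $x$ and, when $X$ depends on them, over $Z$ and $\theta$. The norm $\nl{\cdot}$ is submultiplicative and dominates $\nb{\cdot}$. Let $(\xi_j)$ be the matrix units, normalized for $\|\cdot\|_+$. Summing over the diagonals of the matrices gives
\begin{equation}\label{alg}
\begin{gathered}
\|X\xi X'\|_\pm\le\nl X\,\nl{X'}\,\|\xi\|_\pm,\qquad \|[\varphi,X]\|_+\le C\nl X\,\|\varphi\|_\cG,\\
\sum_j\|X\xi_jX'\|^2+\sum_j\|X'\xi_jX\|^2\le C\|X\|^2\nb{X'}^2 .
\end{gathered}
\end{equation}
\end{notation}

\begin{notation}
We write $\partial_\xi$ for the derivative with respect to the initial datum $Z$, extended complex-linearly in $\xi$. For scalar $X$, the matrix $\nabla X$ is defined by $\partial_\xi X=\tr(\xi\nabla X)$. For $X$ with values in a Hilbert space, $\|\nabla X\|_-^2=\sum_j\|\partial_{\xi_j}X\|^2$. Finally $\delta_{s,\varphi}$ is the derivative at $\epsilon=0$ under $\theta_t\mapsto\theta_t+\epsilon\varphi\mathbf 1_{t\ge s}$.
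\end{notation}

\begin{proposition}\label{pflow}
There is a compact convex neighbourhood $\cZ$ of $0$ in the Hermitian matrices, invariant under translations, under conjugation by $e^{i\varphi}$, and under \eqref{flow} for every $\theta$. There is $c_1>0$, independent of $L$, such that for $Z\in\cZ$
\[
\nb{U_{t,s}}\le Ce^{-m(t-s)},\qquad \nl{U_{t,s}}\le Ce^{-m'(t-s)},\qquad \nl{Z_t}+\nl{Y_t^\tau}\le C .
\]
Moreover
\begin{equation}\label{dZ}
\partial_\xi Z_t=U_t\xi U_t^*,\quad \partial_\xi U_t=-U_t\xi Y_0^t,\quad \partial_\xi Y_0^\tau=-Y_0^\tau\xi Y_0^\tau,\quad \partial_\xi G_t=-G_t\xi Y_0,
\end{equation}
and, with $\eta_s=i[Y_s,\varphi]-iY_s[\varphi,Z_s]Y_s$,
\begin{equation}\label{dth}
\delta_{s,\varphi}Z_t=i\mathbf 1_{s<t}\,U_{t,s}[\varphi,Z_s]U_{t,s}^*,\qquad \delta_{s,\varphi}Y_0=U_s^*\eta_sU_s .
\end{equation}
\end{proposition}

By \eqref{alg}, $\|\eta_s\|_+\le C\|\varphi\|_\cG$. Only the gradient of $\varphi$ enters this bound. This is how gauge invariance compensates for the long range of $W$.

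\subsection{Structure of the vacuum}

Let $\mathbb{P}^0$ be the law of $\theta_t=\sqrt\alpha\sum_lg_lB_l(t)$, where the $B_l$ are independent Brownian motions. By a \emph{functional} we mean a smooth function of finitely many of the $Z_t$, $U_{t,s}$, $Y_t^\tau$, to which a linear function of some $\theta_t$ may be added. Its values lie in a finite-dimensional Hilbert space.

\begin{proposition}\label{pvac}
The eigenvalue $E_0$ is simple, $\Psi_0$ is invariant under translations and rotations of $\T$, and its phase can be chosen so that $f_0(Z)=\langle\Psi_0,\Omega_Z\rangle>0$ on $\cZ$. The densities $e^{tE_0+S_t}f_0(Z_t)/f_0(Z)$ with respect to $\mathbb{P}^0$ define Markov laws $\mathbb{P}_Z$. Write $\E_Z$ for their expectation, $\cP_tF=\E_ZF(Z_t)$, and $\Yt=Y_0-\E_ZY_0$.
\begin{enumerate}
\item For $\Phi\in\cF_0$ let $F_\Phi(Z)=\langle\Phi,\Omega_Z\rangle/f_0(Z)$. For $\Phi\in\cF_1$ let $\Theta_\Phi(Z)$ be the linear form $u\mapsto\langle\Phi,(u,0)\wedge\Omega_Z\rangle/f_0(Z)$. These functions on $\cZ$ determine $\Phi$, and
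\begin{equation}\label{FK}
F_{e^{-t\HH}\Phi}=\cP_tF_\Phi,\qquad \Theta_{e^{-t\HH}\Phi}=\E_Z\big[\Theta_\Phi(Z_t)U_t\big].
\end{equation}
\item We have $\nabla\log f_0=\E_ZY_0$. For every functional $X$ and smooth $F$,
\begin{gather}
\nabla\E_ZX=\E_Z\nabla X+\E_Z[X\otimes\Yt],\qquad \|\E_Z[X\otimes\Yt]\|_+^2\le C\alpha\Var_ZX,\label{grad}\\
\Var_ZF(Z_t)\le C\alpha\,\cP_t\|\nabla F\|_-^2 .\label{varF}
\end{gather}
If $X$ is scalar, then, regarding $\nabla X$ as $\cH$-valued,
\begin{equation}\label{hess}
\|\nabla\nabla\E_ZX-\E_Z\nabla\nabla X\|_-^2\le C\,\E_Z\|\nabla X\|^2+C\Var_ZX .
\end{equation}
\item The semigroup $\cP_t$ has a unique invariant probability $\nu$, and
\begin{equation}\label{nu}
\Psi_0=\int\frac{\Omega_Z}{f_0(Z)}\,d\nu(Z),\qquad \Var_\nu F\le C\alpha\int\|\nabla F\|_-^2\,d\nu .
\end{equation}
\item Let $\E$ be the expectation for $\mathbb{P}=\int\mathbb{P}_Z\,d\nu(Z)$. Then
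\begin{equation}\label{poinc}
\Var X\le C\alpha\,\E\Big[\|\nabla X\|_-^2+\int_0^\infty\sum_l\|\delta_{s,g_l}X\|^2ds\Big].
\end{equation}
Moreover $\E\theta_t=0$ and $\E\,\theta_t(x)\theta_t(y)=\alpha t\,W_t(x-y)$, where $|\WW_t-\WW|\le C\alpha\WW$.
\end{enumerate}
\end{proposition}

\subsection{Form of the correlation functions}

We put $\Gb_t=\E G_t$, $\Gt_t=G_t-\Gb_t$ and $\cC_t=V_2^*e^{-t\HH}V_2$. On $\cH$, we denote by $\Gb_t^{\otimes2}$ the map $A\mapsto\Gb_tA\Gb_t$, and by $W$ the multiplication of $A(x,y)$ by $W(x-y)$. The same goes for $W_t$. In Fourier variables $A(p,q)$, the total momentum is $p-q$.

For a function $\phi$ on $\T^*$, let $(\phi*\WW)(p)=L^{-3}\sum_k\WW(k)\phi(p+k)$. Given $1/L\le\kappa\le1$ and $p_0,q_0\in\T^*$, let
\[
w_{p_0}(p)=\kappa+|p-p_0|,\qquad \|A\|_w=\|w_{p_0}A\|+\|Aw_{q_0}\| .
\]
For $w=w_{p_0}$ and $1<s<3$ we have
\begin{equation}\label{conv}
L^{-3}\sum_pw(p)^{-2}\le C,\qquad w^{-s}*\WW\le C_s\,w^{1-s},\qquad \|WA\|\le C\|wA\| .
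\end{equation}
The first bound follows from $\kappa L\ge1$. For the second, split the sum over $k$ at $|k|=w(p)/2$ and $|k|=2w(p)$. The third follows from the second by Schur's test with the function $w^{-3/2}$. It also holds for every kernel whose Fourier transform is bounded in modulus by $\WW$.

\begin{proposition}\label{pcorr}
Let $t\ge0$ be an integer.
\begin{enumerate}
\item For $\Phi\in\cX_1$ and $\Phi\in\cX_2$ respectively,
\begin{equation}\label{dual}
\langle\Phi,V_1u\rangle=\int\Theta_\Phi u\,d\nu,\qquad \Big|\langle\Phi,V_2A\rangle-\int\partial_AF_\Phi\,d\nu\Big|\le C\alpha\|A\|_-\Big(\int\|\nabla F_\Phi\|_-^2d\nu\Big)^{1/2}.
\end{equation}
Also $\Theta_{V_1u}=\E_Z[u^*G_0]$, and $F_{V_2A}=\E_Z\tr A^*(Z-ZY_0Z)$ up to a constant.
\item We have $V_1^*e^{-t\HH}V_1=\Gb_t$. The spectral measure of $\HH$ compressed by $V_1$ is a scalar and even Fourier multiplier. With $\gamma=(\omega+M)/2\omega\in[\frac12,1]$,
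\begin{equation}\label{free}
\nl{\Gb_t-\gamma e^{-t\omega}}\le C\sqrt\alpha\,e^{-\mb t}.
\end{equation}
\item We have $\cC_tA=\Gb_t^{\otimes2}A+\E[\Gt_tA\Gt_t^*]+\mathcal A_tA$, where
\begin{equation}\label{annih}
|\langle A',\mathcal A_tA\rangle|\le C\alpha e^{-2\mb t}\|A'\|_-\|A\|_- .
\end{equation}
For every scalar Fourier multiplier $\phi\ge0$ and unit vector $u\in\hh$,
\begin{equation}\label{mult}
\E\|\phi\Gt_tu\|^2+\E\|\phi\Gt_t^*u\|^2\le C\alpha e^{-2\mb t}\Big(\|\phi^2*\WW\|_\infty+L^{-3}\sum_p\phi(p)^2\Big).
\end{equation}
In particular $\nb{\cC_t-\Gb_t^{\otimes2}}\le C\alpha e^{-2\mb t}$.
\item For all $\kappa,p_0,q_0$ as above,
\begin{equation}\label{coul}
\Big|\big\langle A',\big(\cC_t-\Gb_t^{\otimes2}-\alpha t\,\Gb_t(p_0)\Gb_t(q_0)W_t\big)A\big\rangle\Big|\le C\alpha\kappa^{-0.51}e^{-2\mb t}\|A'\|_w\|A\|_w .
\end{equation}
\end{enumerate}
\end{proposition}

\section{Proof of Theorem \ref{main}}

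\subsection{Strategy and tools of the proof}

Formula \eqref{coul} says that a pair propagates like two \emph{exactly dressed} particles, up to a Coulomb attraction. The mass shift therefore never has to be computed. Trial states then give a lower bound on the number of bound states. For the upper bound we must know that $\cC_t$ sees every low-lying state. This is Theorem \ref{compl}, which we prove first.

\head{Proof of Theorem \ref{compl}}

Fix $k\in\{1,2\}$ and write $V=V_k$. For $k=2$, put $\Theta_\Phi=\nabla F_\Phi$. We use two seminorms on $\cX_k$:
\[
n_0(\Phi)^2=\int\|\Theta_\Phi\|^2d\nu,\qquad n_1(\Phi)^2=\int\|\nabla\Theta_\Phi\|_-^2d\nu .
\]
By \eqref{FK} and Proposition \ref{pflow}, $\HH\ge m$ on $\cX_1$. Hence $\HH\ge0$ in both cases. By \eqref{free} and Proposition \ref{pcorr}(3) at $t=0$, we have $c\le V^*V\le C$.

\paragraph{Step 1: the two-norm inequality.} We claim that
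\begin{equation}\label{LY}
n_0(e^{-t\HH}\Phi)\le Cn_0(\Phi),\qquad n_1(e^{-t\HH}\Phi)\le Ce^{-(k+2)m't}n_1(\Phi)+Cn_0(\Phi),
\end{equation}
and that $n_1(VA)\le C\|A\|$ for all $A$ in the domain of $V$.

For $k=1$, take $X=\Theta_\Phi(Z_t)U_t$. By \eqref{dZ},
\[
\partial_\xi X=\big(\partial_{U_t\xi U_t^*}\Theta_\Phi\big)(Z_t)\,U_t-X\xi Y_0^t .
\]
For $k=2$, take $X=F_\Phi(Z_t)$. Then $\nabla X=U_t^*\Theta_\Phi(Z_t)U_t$ and
\[
\partial_\xi\nabla X=U_t^*\big(\partial_{U_t\xi U_t^*}\Theta_\Phi\big)(Z_t)\,U_t-Y_0^t\xi\,\nabla X-\nabla X\,\xi Y_0^t .
\]
In both formulas the first term contains $k+2$ factors $U_t$ or $U_t^*$. By \eqref{alg}, its contribution to the norm $\|\cdot\|_-$ is at most $Ce^{-(k+2)m't}\|\nabla\Theta_\Phi(Z_t)\|_-$. The other terms contribute at most $C\|\Theta_\Phi(Z_t)\|$. We now apply \eqref{grad}, and for $k=2$ also \eqref{varF} and \eqref{hess}. Integrating against the invariant measure $\nu$ gives \eqref{LY}.

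The bound on $n_1(VA)$ is obtained in the same way from Proposition \ref{pcorr}(1). For $k=1$ we use $\partial_\xi(u^*G_0)=-u^*G_0\xi Y_0$. For $k=2$, the functional $X=\tr A^*(Z-ZY_0Z)$ satisfies $\nabla X=G_0^*A^*G_0$ and $\partial_\xi\nabla X=-Y_0\xi\nabla X-\nabla X\xi Y_0$. Also $\Var_ZX\le C\|A\|^2$, by \eqref{grad} and duality.

\paragraph{Step 2: the null space.} We claim that $n_0(\Phi)=0$ implies that $\Phi$ has spectral support in $[(k+2)m,\infty)$.

Let $\mathcal S$ be the support of $\nu$. On finite time intervals $\mathbb{P}_Z$ is equivalent to $\mathbb{P}^0$, which has full support, and the flow is continuous in $(Z,\theta)$. Hence $\mathcal S$ is invariant under the flow for every $\theta$. By \eqref{dZ} and the convexity of $\cZ$,
\[
\operatorname{dist}(Z_t,\mathcal S)\le C_Le^{-2mt}\qquad\text{for all }Z\in\cZ .
\]
If $k=1$, then $\Theta_\Phi$ vanishes on $\mathcal S$, and \eqref{FK} gives $\sup\|\Theta_{e^{-t\HH}\Phi}\|\le C_Le^{-3mt}$. If $k=2$, then $\nabla F_\Phi$ vanishes on $\mathcal S$. So does $F_\Phi$, by \eqref{nu} and $\Phi\perp\Psi_0$. Taylor's formula gives $\sup|\cP_tF_\Phi|\le C_Le^{-4mt}$. These suprema are norms on the finite-dimensional space $\cX_k$, which proves the claim.

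\paragraph{Step 3: the complement of $\operatorname{Ran}V$.} Let $Q=1-V(V^*V)^{-1}V^*$. By \eqref{dual}, $\|V^*\Phi\|\le Cn_0(\Phi)$ for every $\Phi$. If $V^*\Phi=0$, then \eqref{dual} gives $\|\int\Theta_\Phi d\nu\|\le C\alpha\,n_0(\Phi)$, and \eqref{nu} yields
\[
n_0(\Phi)\le C\sqrt\alpha\,n_1(\Phi).
\]
For such $\Phi$, Step 1 therefore gives
\[
n_1(Qe^{-t\HH}\Phi)\le n_1(e^{-t\HH}\Phi)+C\|V^*e^{-t\HH}\Phi\|\le C\big(e^{-(k+2)m't}+\sqrt\alpha\big)n_1(\Phi).
\]
Apply this to an eigenvector $\Phi\in\operatorname{Ran}Q$ of $Qe^{-t\HH}Q$. If $n_1(\Phi)\ne0$, it bounds the eigenvalue. If $n_1(\Phi)=0$, then $n_0(\Phi)=0$, and the eigenvalue is at most $e^{-(k+2)mt}$ by Step 2. We fix $t$ large and then take $\alpha$ small, to obtain
\[
Qe^{-t\HH}Q\le\tfrac14e^{-\lambda_kt}.
\]
For $\Phi$ as in \eqref{eqcompl} it follows that
\[
e^{-\lambda_kt/2}\|\Phi\|\le\|e^{-t\HH/2}\Phi\|\le\tfrac12e^{-\lambda_kt/2}\|\Phi\|+\|(1-Q)\Phi\| .
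\]
As $\|(1-Q)\Phi\|\le C\|V^*\Phi\|$, this proves \eqref{eqcompl}.

\paragraph{Step 4: the electron.} At momentum $p$, the map $V_1^*$ sends $\mathbf 1(\HH\le\lambda_1)\cX_1$ injectively into $\mathbb{C}^2$. The compressed spectral measure is scalar, so each of its atoms is an eigenvalue of multiplicity at least two. Thus, if $\cE(p)\le\lambda_1$, it is a double eigenvalue and the only one not exceeding $\lambda_1$, and
\begin{equation}\label{pole}
0\le\Gb_t(p)-z(p)e^{-t\cE(p)}\le e^{-\lambda_1t},\qquad c\le z(p)\le1 .
\end{equation}
By \eqref{free} at $t=0,1,2$, the spectral measure at $p$ has mass at least $1/3$, and it integrates $(e^{-\lambda}-e^{-\omega(p)})^2$ to at most $C\sqrt\alpha$. The last two assertions of the theorem follow.\hfill$\Box$

\medskip
From now on $\lambda_1=2m$, $\lambda_2=3m$ and $V=V_2$. We choose $P_0$ so that $\omega(P)\le1.001\,m$ for $|P|\le P_0$. For these momenta and small $\alpha$,
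\[
\Sigma(P)\le\cE(P)+\cE(0)\le2.002\,m .
\]
We write $\cH_P$ for the subspace of $\cH$ with total momentum $P$.

\subsection{Upper and lower bounds on the number of bound states}

\head{Upper bound}

We first show that for each $\delta>0$, the number of eigenvalues of $\cC_t-\Gb_t^{\otimes2}$ on $\cH_P$ that exceed $\delta$ is bounded independently of $t$, $L$ and $P$.

By \eqref{annih}, the form of $\mathcal A_t$ is at most $Ce^{-c_1R}\|A\|^2$ when $A(x,y)$ vanishes for $|x-y|\le R$. This condition has codimension at most $CR^3$ in $\cH_P$.

In the orthonormal basis of plane waves, the $(p,p')$ block of $A\mapsto\E[\Gt_tA\Gt_t^*]$ on $\cH_P$ has norm at most
\[
s(p,p')=\tfrac12\,\E\big(\|\Gt_t(p,p')\|^2+\|\Gt_t(p-P,p'-P)\|^2\big).
\]
For $B\subset\T^*$ we have $\|\mathbf 1_B*\WW\|_\infty\le C(|B|/L^3)^{1/3}$. Hence \eqref{mult} gives
\[
\sum_{p\in B}s(p,p')\le C\big(|B|/L^3\big)^{1/3},
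\]
and the same bound holds for the sum over $p'$. Each row or column thus has at most $CL^3/R$ entries larger than $R/L^3$, and their sum is at most $CR^{-1/3}$. By Schur's test, these entries form an operator of norm at most $CR^{-1/3}$. The remaining entries form an operator of Hilbert-Schmidt norm at most $CR$. Taking $R$ large proves the assertion.

Now suppose that $b_j(P)\ge\epsilon$, and put $\lambda=\Sigma(P)-\epsilon\le3m$. By \eqref{eqcompl}, the operator $e^{-t\HH/2}VV^*e^{-t\HH/2}$ has at least $j$ eigenvalues that are at least $c^2e^{-t\lambda}$ at momentum $P$. Hence so does $\cC_t$ on $\cH_P$. On the other hand $\nb{V_1}\le1$ gives $\Gb_t(p)\le e^{-t\cE(p)}$, so $\Gb_t^{\otimes2}\le e^{-t\Sigma(P)}$ on $\cH_P$. Choose an integer $t$ with $c^2e^{\epsilon t}\ge2$. Then $\cC_t-\Gb_t^{\otimes2}$ has at least $j$ eigenvalues that are at least $\frac12c^2e^{-3mt}$. This bounds $j$ in terms of $\epsilon$, and proves part 2 of Theorem \ref{main}.

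\head{Lower bound}

Fix $\alpha>0$ and an integer $N$. Let $p_0-q_0=P$ realize the minimum $\Sigma=\Sigma(P)$. Since $\cE\ge m$, both $\cE(p_0)$ and $\cE(q_0)$ are at most $1.002\,m$. Let $\kappa$ be small, let $t=\lceil3m^{-1}\log(1/\kappa)\rceil$, and let $L$ be large in terms of $\kappa$ and $N$.

We consider $A\in\cH_P$ of the form $A(p_0+k,q_0+k)=a(k)\,\mathrm{Id}_{\mathbb{C}^2}$, with $a$ even and supported in $|k|\le\kappa$. For $s\in\{t,2t\}$ we claim that
\begin{equation}\label{trial}
e^{s\Sigma}\langle A,\cC_sA\rangle=z(p_0)z(q_0)\big(\|A\|^2+\alpha s\langle A,W_sA\rangle\big)+O(\kappa^{4/3})\|A\|^2 .
\end{equation}
Indeed $e^{s(\Sigma-2\mb)}\le C\kappa^{-0.024}$ and $\|A\|_w\le4\kappa\|A\|$. So the error in \eqref{coul} contributes $O(\kappa^{1.46})$. As $\nl{\Gb_s}\le Ce^{-m's}$, the function $k\mapsto\Gb_s(p_0+k)\Gb_s(q_0+k)$ has a Taylor expansion with remainder $O(|k|^2e^{-2m's})$. Its linear term drops out because $a$ is even. Finally \eqref{pole} gives $e^{s\cE(p_0)}\Gb_s(p_0)=z(p_0)+O(\kappa^2)$, and likewise at $q_0$. This proves \eqref{trial}.

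Put $T=e^{-t(\HH-\Sigma)}$ and $\Phi=T^{1/2}VA$. Then $\|\Phi\|^2\le C\|A\|^2$, and
\begin{equation}\label{gain}
\langle\Phi,(T-1)\Phi\rangle=z(p_0)z(q_0)\,\alpha t\,\langle A,(2W_{2t}-W_t)A\rangle+O(\kappa^{4/3})\|A\|^2 .
\end{equation}

Let $a_i$ be the indicator function of $|k|\le\kappa_i=R^{-i}\kappa$, for $1\le i\le N$. Set
\[
I_{ij}=L^{-6}\sum_{k,k'}a_i(k)\WW(k-k')a_j(k').
\]
For large $L$ we have $I_{ii}\ge c\kappa_i^4$, and $0\le I_{ij}\le C\kappa_i\kappa_j^3$ when $i<j$. Hence $I_{ij}(I_{ii}I_{jj})^{-1/2}\le CR^{-|i-j|}$. We fix $R$, independent of $N$, so large that this normalized matrix lies between $\frac12$ and $\frac32$.

Take $a=(2L^3)^{-1/2}\sum_i\zeta_iI_{ii}^{-1/2}a_i$ with $\zeta\in\mathbb{C}^N$. Then $\langle A,WA\rangle\ge\frac12|\zeta|^2$ and $\|A\|^2\le C_N\kappa^{-1}|\zeta|^2$. Since $a_i\ge0$ and $|\WW_s-\WW|\le C\alpha\WW$, we also have $|\langle A,(W_s-W)A\rangle|\le C\alpha|\zeta|^2$. For $\alpha$ below a constant that does not depend on $N$, we obtain
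\[
\langle A,(2W_{2t}-W_t)A\rangle\ge\tfrac14|\zeta|^2\ge c_N\kappa\|A\|^2 .
\]
We now fix $\kappa$ so small, in terms of $\alpha$ and $N$, that this term dominates the error in \eqref{gain}. Then $T\ge1+\epsilon$ on an $N$-dimensional subspace of $\cX_2$ of momentum $P$, where $\epsilon>0$ does not depend on $L$ or $P$. The min-max principle gives $b_N(P)\ge t^{-1}\log(1+\epsilon)$. This proves part 1.\hfill$\Box$

\subsection{Proof of Theorem \ref{bohr}}

We take $\kappa=\alpha$, $p_0=q_0=0$, $w(p)=\alpha+|p|$ and $t=\lceil3m^{-1}\log(1/\alpha)\rceil$. Below, $s\in\{t,2t,3t\}$, so that $e^{(m-\mb)s}\le C\alpha^{-0.009}$. Let
\[
\cD=\{p:\ t(\omega(p)-m)\le R_0\},\qquad \mu=\cE(0),
\]
where $R_0$ is a large constant, fixed in Steps 1 and 3. Constants in error terms may depend on $R_0$.

\paragraph{Step 1: the dispersion relation.} By \eqref{free} and evenness, $d_s=e^{ms}(\Gb_s-\gamma e^{-s\omega})$ satisfies
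\[
|d_s(p)|\le C\alpha^{0.49},\qquad |d_s(p)-d_s(0)|\le C\alpha^{0.49}|p|^2 .
\]
On $\cD$ the function $\Gb_s$ is thus comparable to $e^{-ms}$, and \eqref{pole} gives
\begin{equation}\label{pole2}
\Gb_s(p)=z(p)e^{-s\cE(p)}\big(1+O(\alpha^3)\big).
\end{equation}
Taking the logarithm of $\Gb_{2t}/\Gb_t$, we find
\begin{equation}\label{disp}
t|\mu-m|\le C\alpha^{0.49},\qquad \cE(p)-\mu=\omega(p)-m+O(\alpha^{0.49}|p|^2+\alpha^3)\quad\text{on }\cD .
\end{equation}
Outside $\cD$ we have $\Gb_t(p)\le(e^{-R_0}+o(1))e^{-mt}$. By \eqref{pole}, this forces $\cE(p)\ge\mu+1/t$ if $R_0$ is large. Hence $m_e=\mu+O(\alpha^3)$, and the expansion of $\Sigma(P)$ follows.

\paragraph{Step 2: three moments.} Let $\cH_\cD$ be the space of $A$ with Fourier kernel supported in $\cD\times\cD$. We write $\cO$ for any operator on $\cH_\cD$ whose matrix elements are bounded by $C\alpha^{1/3}\|A'\|_w\|A\|_w$. Note that $\alpha\|A\|\le\|A\|_w$. Define
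\[
T=e^{-t(\HH-2\mu)}\ \text{ on }\cX_2,\qquad \mathsf n=(e^{t\mu}\Gb_t)^{-1/2},\qquad JA=T^{1/2}V(\mathsf nA\mathsf n),
\]
and let $T_0$ be the multiplier $e^{-t(\cE(p)+\cE(q)-2\mu)}$ on $\cH_\cD$.

The multipliers $\mathsf n(p)\mathsf n(q)$, $T_0$ and $e^{2s\mu}\Gb_s(0)^2$ are bounded on $\cD\times\cD$, and are of the form $1+O(\alpha^{0.49}+t|p|^2+t|q|^2)$. By the last bound in \eqref{conv}, multiplying $\alpha tW$ on either side by one of them changes it by $\cO$. Likewise $\alpha t(W_s-W)=\cO$. Therefore \eqref{coul} and \eqref{pole2} give
\begin{equation}\label{mom}
J^*T^jJ=T_0^j+(j+1)\alpha tW+\cO,\qquad j=0,1,2 .
\end{equation}
It follows that
\[
(TJ-JT_0)^*(TJ-JT_0)=(3-2-2+1)\alpha tW+\cO=\cO .
\]
If $\Pi$ is the orthogonal projection onto $\operatorname{Ran}J$, we get
\begin{equation}\label{resid}
\|\Pi^\perp TJA\|^2\le C\alpha^{1/3}\|A\|_w^2 .
\end{equation}

\paragraph{Step 3: we have $\Pi^\perp T\Pi^\perp\le\frac12$.} Let $\Phi\perp\operatorname{Ran}J$ be a unit vector and $\Phi'=T^{1/2}\Phi$. Then $V^*\Phi'\perp\cH_\cD$. By Proposition \ref{pcorr}(3), the compression of $V^*TV=e^{2t\mu}\cC_t$ to $\cH_\cD^\perp$ has norm at most $e^{-R_0}+o(1)$. Hence $\|V^*\Phi'\|^2\le e^{-R_0}+o(1)$. The component of $\Phi'$ with $\HH>3m$ has norm $o(1)$. Applying \eqref{eqcompl} to the other component gives $\|\Phi'\|\le c^{-1}e^{-R_0/2}+o(1)$, with $c$ independent of $R_0$. This proves the claim for large $R_0$.

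\paragraph{Step 4: comparison with a two-body operator.} Let $|\lambda|\le C\alpha^2$ and $x=e^{-t\lambda}$. The number $\mathcal N_P(\lambda)$ of $j$ with $e_j(P)<2\mu+\lambda$ is the number of positive eigenvalues of $T-x$ at momentum $P$. With $\mathsf k=(1-T_0)/t$, formula \eqref{mom} gives
\[
J^*(T-x)J=t(\lambda-\mathsf k+\alpha W)+\cO .
\]
Since $x\ge\frac34$, Step 3 and the Cauchy-Schwarz inequality give
\[
T-x\le\Pi(T-x)\Pi+4\,\Pi T\Pi^\perp T\Pi .
\]
By \eqref{resid} and the min-max principle, $\mathcal N_P(\lambda)$ lies between the numbers of eigenvalues below $\lambda$ of the two operators
\[
\mathsf k^\pm-\alpha W\ \text{ on }\cH_\cD\cap\cH_P,\qquad \mathsf k^\pm=\mathsf k\pm C\alpha^{1/3}\big(w(p)^2+w(q)^2\big).
\]
By \eqref{disp}, $\mathsf k^\pm\ge c(|p|^2+|q|^2)-o(\alpha^2)$ on $\cD\times\cD$. Moreover $\mathsf k^\pm=(|p|^2+|q|^2)/2m_*+o(\alpha^2)$ when $p,q=O(\alpha)$.

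\paragraph{Step 5: the limit.} Let $|P|\le R\alpha$ and $\lambda=|P|^2/4m_*-b\alpha^2$ with $b>0$. Then $\mathsf k^\pm-\lambda\ge c\,w^2$. By the Birman-Schwinger principle, we must count the eigenvalues larger than $1$ of
\[
\alpha(\mathsf k^\pm-\lambda)^{-1/2}\,W\,(\mathsf k^\pm-\lambda)^{-1/2}.
\]
Put $p=P/2+\alpha k$, and regard the kernel as a step function of $(k,k')\in\mathbb{R}^6$. The mesh $2\pi/(\alpha L)$ tends to zero. The part of the operator where $|k|>R'$ or $|k'|>R'$ has norm at most $C/R'$, by \eqref{conv}. So does the part where $|k-k'|<1/R'$, by Young's inequality. On the rest the kernel is bounded and converges almost everywhere, hence in Hilbert-Schmidt norm.

The operator therefore converges in norm to the Birman-Schwinger operator, at energy $-b$, of the hydrogenic Hamiltonian
\[
\frac{|k|^2}{m_*}-\frac1{|x|}\qquad\text{on }L^2\big(\mathbb{R}^3,M_2(\mathbb{C})\big).
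\]
The negative eigenvalues of this Hamiltonian are $-m_*/4n^2$, with multiplicity $4n^2$. The counts converge whenever $-b$ is not one of them. This proves the expansion of $b_j(P)$.

If $|P|\ge R\alpha$ with $R$ large, \eqref{conv} gives $\mathsf k^--\alpha W\ge c(|p|^2+|q|^2)-C\alpha^2>0$, so $\mathcal N_P(0)=0$. The formula for the gap follows.

At $P=0$, all the maps above commute with the rotations of the cube, so the counts hold in each isotypic component. The hydrogenic ground states are a radial function times $\mathrm{Id},\sigma_1,\sigma_2,\sigma_3$. This proves Remark \ref{ortho}.\hfill$\Box$

\section{Proofs of the results on the flow and the vacuum}\label{proofs}

\subsection{On the flow: Proposition \ref{pflow}}

After conjugation by $e^{-i\theta_t}$ we may drop $\dot\theta$. Then $M$ and $K$ are time-dependent Hermitian nearest-neighbour matrices with bounded entries, such that $M\ge m$ and $\nb K\le\sqrt3$.

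Fix $r<1$ with $(1-r^2)\sqrt3\le rm$. For a real function $\varrho$ with Lipschitz constant at most $c_0$, write $X_\varrho=e^\varrho Xe^{-\varrho}$. Then $\nb{M_\varrho-M}+\nb{K_\varrho-K}\le Cc_0$. Let $\cZ$ be the set of Hermitian $Z$ with $\nb{Z_\varrho}\le r$ for all such $\varrho$.

Suppose that $\nb{Z_\varrho}=r$, and let $u,v$ be unit vectors with $Z_\varrho v=ru$ and $Z_\varrho^*u=rv$. By \eqref{flow},
\[
\operatorname{Re}\langle u,\dot Z_\varrho v\rangle\le-2rm+(1-r^2)\sqrt3+Cc_0<0
\]
if $c_0$ is small. So $\cZ$ is invariant. Taking $\varrho=c_0|\cdot-y|$ gives $|Z_t(x,y)|\le e^{-c_0|x-y|}$.

Let $h=M-Z_tK$ and $\mathsf N=1-Z_t^2$, so that $1-r^2\le\mathsf N\le1$. A direct computation gives $\dot{\mathsf N}=-h\mathsf N-\mathsf Nh^*+2(M+Z_tMZ_t)$. Hence, with $U=U_{t,s}$,
\[
\partial_t\big(U^*\mathsf N^{-1}U\big)=-2U^*\mathsf N^{-1}(M+Z_tMZ_t)\mathsf N^{-1}U\le-2m\,U^*\mathsf N^{-1}U .
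\]
This proves $\nb U\le Ce^{-m(t-s)}$. Since $\nb{h_\varrho}\le C$, we also have $|U(x,y)|\le e^{C(t-s)-c_0|x-y|}$. A weighted geometric mean of these two bounds gives $|U(x,y)|\le Ce^{-m'(t-s)-2c_1|x-y|}$ for some $0<c_1\le c_0/2$. All the stated estimates follow.

The linearization of \eqref{flow} is $\dot\xi=-h\xi-\xi h^*$, which gives $\partial_\xi Z_t$. By Duhamel's formula,
\[
\partial_\xi U_t=\int_0^tU_{t,s}\,U_s\xi U_s^*\,KU_s\,ds=-U_t\xi Y_0^t .
\]
Therefore $\partial_\xi Y_0^\tau=-\int_0^\tau\partial_s(Y_0^s\xi Y_0^s)\,ds=-Y_0^\tau\xi Y_0^\tau$. The formula for $\partial_\xi G_t$ follows from these and from
\begin{equation}\label{cocycle}
Y_0=Y_0^t+U_t^*Y_tU_t .
\end{equation}
Finally, a jump $\epsilon\varphi$ at time $s$ replaces $U_s$ by $e^{i\epsilon\varphi}U_s$, and $Z_s$ by $e^{i\epsilon\varphi}Z_se^{-i\epsilon\varphi}$. Restarting the flow at time $s$ and using \eqref{dZ} and \eqref{cocycle}, we get \eqref{dth}.\hfill$\Box$

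\subsection{On the vacuum: Proposition \ref{pvac}}

\paragraph{The Markov laws.} Let $\mathcal U_t$ solve $\dot{\mathcal U}_t=(-D+i\dot\theta_t)\mathcal U_t$ with $\mathcal U_0=1$, and let $\Gamma(\mathcal U_t)$ be its action on the Fock space. It\^o's formula gives $\E^0\Gamma(\mathcal U_t)=e^{-tH}$.

By \eqref{flow}, $\mathcal U_t(Zv,v)=(Z_tv_t,v_t)$, where $\dot v_t=(M-KZ_t+i\dot\theta_t)v_t$. The map $v\mapsto v_t$ has determinant $e^{S_t}$, because $\theta_t$ has zero sum. Also $\mathcal U_t(u,0)=(U_tu,0)$ modulo the graph of $Z_t$. Therefore
\begin{equation}\label{FK0}
e^{-tH}\Omega_Z=\E^0\big[e^{S_t}\Omega_{Z_t}\big],\qquad e^{-tH}\big((u,0)\wedge\Omega_Z\big)=\E^0\big[e^{S_t}(U_tu,0)\wedge\Omega_{Z_t}\big].
\end{equation}
The vectors $\Omega_Z$ and $(u,0)\wedge\Omega_Z$, with $Z\in\cZ$, span $\cF_0$ and $\cF_1$. Indeed they are polynomial in $Z$, a polynomial that vanishes on $\cZ$ vanishes identically, and generic Slater determinants have this form.

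Let $f^\tau(Z)=\langle\Omega_0,e^{-\tau H}\Omega_Z\rangle=\E^0e^{S_\tau}>0$. By \eqref{dZ}, $\nabla S_\tau=Y_0^\tau$ is bounded uniformly in $\tau$. So $C_L^{-1}\le f^\tau(Z)/f^\tau(0)\le C_L$. For the moment, let $E_0$ be the lowest eigenvalue whose eigenspace is not orthogonal to $\Omega_0$, and let $\Psi_0$ be the normalized projection of $\Omega_0$ onto it. Like $\Omega_0$, it is invariant under translations and rotations. The function $e^{\tau E_0}f^\tau$ converges uniformly to a positive multiple of $f_0$, so $f_0>0$ on $\cZ$. Now \eqref{FK0} shows that the laws $\mathbb{P}_Z$ are well defined and Markov, and it gives \eqref{FK}.

Let $\mathbb{P}_Z^\tau=e^{S_\tau}\mathbb{P}^0/f^\tau(Z)$. On each finite time interval its density converges uniformly to that of $\mathbb{P}_Z$. Moreover $Y_t^\tau\to Y_t$ uniformly, together with its derivatives. It is thus enough to prove identities and inequalities under $\mathbb{P}_Z^\tau$, uniformly in $\tau$. In particular, differentiating $e^{S_\tau}$ gives $\nabla\log f_0=\E_ZY_0$ and the identity in \eqref{grad}.

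\paragraph{Log-concavity.} Vary $\theta_t$ in the direction $\sqrt\alpha\int_0^t\varphi_s\,ds$, with $\int\|\varphi_s\|_\cG^2ds=1$. This is a unit vector of the Cameron-Martin space. Denote the variations by primes. By \eqref{dth}, \eqref{alg} and Young's inequality,
\[
\int_0^\infty\|Z_t'\|^2dt\le C\alpha .
\]
The second variation $Z''$ solves the linearized equation with source $2Z'KZ'+2i\sqrt\alpha\,[\varphi,Z']$. Hence
\[
S_\tau''=2\int_0^\tau\Big(\tr\big(Y_s^\tau Z_s'KZ_s'\big)+i\sqrt\alpha\,\tr\big([Y_s^\tau,\varphi_s]Z_s'\big)\Big)ds,\qquad |S_\tau''|\le C\alpha .
\]
We use the Brascamp-Lieb inequality \cite{BL} in the following form: a probability density $e^{-\mathcal V}$ on $\mathbb{R}^n$ with $\mathcal V''\ge\frac12$ satisfies $\Var X\le2\,\E|\nabla X|^2$. We apply it to piecewise linear interpolations of $\theta$. Our functionals and their derivatives are continuous in $\theta$ for the uniform norm, so we may pass to the limit and obtain
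\begin{equation}\label{BL}
\Var_ZX\le2\alpha\,\E_Z\int_0^\infty\sum_l\|\delta_{s,g_l}X\|^2ds .
\end{equation}
With \eqref{dth} and \eqref{alg}, this gives \eqref{varF} and
\begin{equation}\label{varY}
\Var_Z\tr(\xi Y_0)\le C\alpha\|\xi\|_-^2 .
\end{equation}
The inequality in \eqref{grad} follows from \eqref{varY} by duality, for each component of $X$.

\paragraph{Second derivatives.} Put $\widetilde X=X-\E_ZX$, $y=\tr(\xi\Yt)$ and $y'=\tr(\xi'\Yt)$. Differentiating \eqref{grad} gives
\[
\partial_\xi\partial_{\xi'}\E_ZX=\E_Z\Big[\partial_\xi\partial_{\xi'}X+y'\partial_\xi X+y\,\partial_{\xi'}X+\widetilde X\big(yy'-\tr(\xi Y_0\xi'Y_0)\big)\Big].
\]
The second and third terms are controlled by \eqref{grad}, applied to $\nabla X$. For a bilinear form $\mathsf B$ on $\cH$, with Hilbert-Schmidt norm $\|\mathsf B\|$, the bounds \eqref{BL}, \eqref{dth} and \eqref{varY} give
\[
\Var_Z\mathsf B(\Yt,\Yt)\le C\alpha\,\E_Z\big(\|\mathsf B(\Yt,\cdot)\|^2+\|\mathsf B(\cdot,\Yt)\|^2\big)\le C\alpha^2\|\mathsf B\|^2 .
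\]
By duality, the tensor $\E_Z[\widetilde X\,\Yt\otimes\Yt]$ has Hilbert-Schmidt norm at most $C\alpha(\Var_ZX)^{1/2}$. This controls the term $yy'$. After a permutation of indices, it also controls the part of the last term that is quadratic in $\Yt$. What remains is
\[
-\tr(\xi\,\Xi\,\xi'\,\E_ZY_0)-\tr(\xi\,\E_ZY_0\,\xi'\,\Xi),\qquad \Xi=\E_Z[X\Yt],
\]
which is controlled by \eqref{grad} and the last inequality in \eqref{alg}. This proves \eqref{hess}.

\paragraph{The invariant measure.} Define $\mathcal J_t\Theta=\E_Z[U_t^*\Theta(Z_t)U_t]$ and $\mathcal KF=\E_Z[F(Z_1)\Yt]$. Then $\mathcal J_t$ is a semigroup, of norm at most $Ce^{-2m't}$ for both $\sup\|\cdot\|_+$ and $\sup\|\cdot\|_-$. By \eqref{grad} and \eqref{varF}, $\sup\|\mathcal KF\|_+\le C\alpha\sup\|\nabla F\|_-$. Iterating $\nabla\cP_1=\mathcal J_1\nabla+\mathcal K$ gives, for integer $t$,
\[
\nabla\cP_t=\mathcal J_t\nabla+\sum_{j=0}^{t-1}\mathcal J_j\mathcal K\cP_{t-1-j}.
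\]
Gronwall's lemma yields
\begin{equation}\label{decay}
\begin{aligned}
\sup\|\nabla\cP_tF\|_-&\le Ce^{-2\mb t}\sup\|\nabla F\|_-,\\
\sup\|\nabla\cP_tF-\mathcal J_t\nabla F\|_+&\le C\alpha e^{-2\mb t}\sup\|\nabla F\|_- .
\end{aligned}
\end{equation}
If $\Phi\perp\Psi_0$ is an eigenvector of $H$ in $\cF_0$, then $F_\Phi$ is not constant. So its eigenvalue is at least $E_0+2\mb$. Thus $E_0$ is the lowest eigenvalue, and it is simple.

By \eqref{decay}, $\cP_tF$ converges uniformly to a constant $\int F\,d\nu$. This defines the unique invariant probability. For $F=F_\Phi$ the limit is $\langle\Phi,\Psi_0\rangle$, which is the first formula in \eqref{nu}. The second is the limit of \eqref{varF}.

\paragraph{The stationary law.} We have $\Var X=\int\Var_ZX\,d\nu+\Var_\nu(\E_ZX)$. By \eqref{nu} and \eqref{grad},
\begin{equation}\label{split}
0\le\Var X-\int\Var_ZX\,d\nu\le C\alpha\,\E\|\nabla X\|_-^2+C\alpha^2\int\Var_ZX\,d\nu .
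\end{equation}
Together with \eqref{BL}, this gives \eqref{poinc}.

By uniqueness, $\nu$ is translation invariant, and so is $\mathbb{P}$. As $\theta_t$ has zero sum, $\E\theta_t=0$. Let $X$ be a real linear function of $\theta_t$ with variance $1$ under $\mathbb{P}^0$. Let $S'_\tau$ be the derivative of $S_\tau$ in the corresponding unit Cameron-Martin direction. Under $\mathbb{P}_Z^\tau$, Gaussian integration by parts gives
\[
\Var X=1+\Cov(X,S'_\tau).
\]
The bound on $S''_\tau$ and \eqref{BL} give $\Var S'_\tau\le C\alpha^2$. Hence $\Var_ZX=1+O(\alpha)$, and $\Var X=1+O(\alpha)$ by \eqref{split}. Applying this to the Fourier modes of $\theta_t$ proves the bound on $\WW_t$.\hfill$\Box$

\subsection{On the correlation functions: Proposition \ref{pcorr}}

\paragraph{Part 1.} For a block matrix $B=(B_{ij})$ on $\hh\oplus\hh$, we have
\[
\dG(B)\Omega_Z=\partial_\xi\Omega_Z+\tr(B_{21}Z+B_{22})\,\Omega_Z,\qquad \xi=B_{11}Z+B_{12}-ZB_{21}Z-ZB_{22}.
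\]
Recall that $\nabla\log f_0=\E_ZY_0$. Taking $B_{21}=A^*$ as the only nonzero block gives $F_{V_2A}$. Taking $B_{11}$ of rank one, and using the anticommutation relations, gives $\Theta_{V_1u}$.

The first identity in \eqref{dual} follows from \eqref{nu}. Taking $B_{12}=A$, we get from \eqref{nu}, for $\Phi\in\cX_2$,
\[
\langle\Phi,V_2A\rangle=\int\partial_AF_\Phi\,d\nu+\int F_\Phi\,\E_Z\tr(AY_0)\,d\nu,\qquad \int F_\Phi\,d\nu=0 .
\]
By \eqref{split}, \eqref{varY} and \eqref{dZ}, the variance of $\tr(AY_0)$ under $\mathbb{P}$ is at most $C\alpha\|A\|_-^2$. The Cauchy-Schwarz inequality and \eqref{nu} complete the proof of \eqref{dual}.

\paragraph{Part 2.} Part 1, \eqref{FK} and the Markov property give $V_1^*e^{-t\HH}V_1=\E G_t$. The Hamiltonian commutes with the parity $(\psi_1,\psi_2)(x)\mapsto(\psi_1,-\psi_2)(-x)$ and with the time reversal $\psi_j\mapsto\sigma_2\overline{\psi_j}$. Both preserve $\Psi_0$ up to a phase. Parity makes the compressed spectral measure even in $p$. Time reversal then excludes its components along the Pauli matrices.

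For $\theta=0$, the solution of \eqref{flow} starting at $0$ is a Fourier multiplier that converges to the stationary point $Z_*=-K/(\omega+M)$. So $Z_*\in\cZ$. At this point $U_t=e^{-t\omega}$, $Y_t=-K/2\omega$ and $G_t=\gamma e^{-t\omega}$.

Let $\nl\cdot_2$ be defined like $\nl\cdot$, with the supremum over $(Z,\theta)$ replaced by the norm of $L^2(\mathbb{P})$. We have $\nl{XX'}_2\le\nl X_2\nl{X'}$, and the same with the roles exchanged. Also $\E|\theta_t(x)-\theta_s(x)|^2\le C\alpha|t-s|$, since $W(0)\le C$.

Fix $t$ and put $\vartheta_s=\theta_s-\theta_t$. Then $e^{-i\vartheta_s}Z_se^{i\vartheta_s}$ solves the Riccati equation for $e^{-i\vartheta_s}De^{i\vartheta_s}$, and it equals $Z_t$ at $s=t$. Replace $\vartheta$ by $\sigma\vartheta$ in the coefficients, with $0\le\sigma\le1$, and keep the initial datum. The $\sigma$-derivative of the coefficients has $\nl\cdot_2$-norm at most $C\sqrt{\alpha(t-s)}$. By Duhamel's formula and Proposition \ref{pflow}, the $\sigma$-derivative of the solution at time $t$ has $\nl\cdot_2$-norm at most $C\sqrt\alpha$. At $\sigma=0$ the solution is within $Ce^{-2m't}$ of $Z_*$. Letting $t\to\infty$ and using stationarity, we get
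\[
\nl{Z_s-Z_*}_2\le C\sqrt\alpha .
\]
Consequently $\nl{e^{-i\theta_s}(M-Z_sK)e^{i\theta_s}-\omega}_2\le C\sqrt{\alpha(1+s)}$. Duhamel's formula for $e^{-i\theta_t}U_t$ now gives
\[
\nl{U_t-e^{-t\omega}}_2\le C\sqrt\alpha\,(1+t)^2e^{-m't}.
\]
Integrating, we find $\nl{Y_t+K/2\omega}_2\le C\sqrt\alpha$. These three estimates imply \eqref{free}.

\paragraph{Part 3.} Let $F=F_{V_2A'}$. By Part 1, \eqref{grad} and \eqref{varY},
\[
\big\|\nabla F-\E_Z[G_0^*A'^*G_0]\big\|_+\le C\alpha\|A'\|_-,\qquad \|\nabla F\|_-\le C\|A'\|_- .
\]
By the Markov property, $\mathcal J_t$ maps $\E_Z[G_0^*A'^*G_0]$ to $\E_Z[G_t^*A'^*G_t]$. Apply \eqref{dual} to $\Phi=e^{-t\HH}V_2A'$, for which $F_\Phi=\cP_tF$, and use \eqref{decay}. We obtain
\[
\big|\langle A',\cC_tA\rangle-\E\tr(A'^*G_tAG_t^*)\big|\le C\alpha e^{-2\mb t}\|A'\|_-\|A\|_- ,
\]
which is \eqref{annih}.

Put $G_{t,s}=(1-Z_tY_t)U_{t,s}$. Restarting the flow at time $s$ gives
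\[
\delta_{s,\varphi}G_t=\begin{cases}
i\varphi G_t-i[\varphi,G_{t,s}]U_s-iG_{t,s}[\varphi,Z_s]Y_sU_s,&s<t,\\
-Z_tU_{s,t}^*\eta_sU_s,&s>t .
\end{cases}
\]
Apart from $i\varphi G_t$, each term has the form $X\xi X'$, where $\xi$ is linear in $\varphi$ and
\[
\nl X\,\|\xi\|_+\,\nl{X'}\le Ce^{-m'\max(s,t)}\|\varphi\|_\cG .
\]
The derivative $\partial_\xi G_t=-G_t\xi Y_0$ has the same form, with $\nl X\,\nl{X'}\le Ce^{-m't}$. For a unit vector $u$ and any $v\in\hh$,
\[
\sum_j\|\phi X\xi_jX'u\|^2\le C\nl X^2\nl{X'}^2L^{-3}\sum_p\phi(p)^2,\qquad \sum_l\|\phi g_lv\|^2=\langle v,(\phi^2*\WW)v\rangle .
\]
The first bound also applies, up to the square of the norm of the map $\varphi\mapsto\xi$, when $(\xi_j)$ is replaced by the image of $(g_l)$. Hence \eqref{poinc} gives, for every real constant $\beta$,
\begin{equation}\label{key}
\E\|\phi(\Gt_t-i\beta\theta_t)u\|^2\le C\alpha(1+t)\Big(\E\big\|(\phi^2*\WW)^{1/2}(G_t-\beta)u\big\|^2+e^{-2m't}L^{-3}\sum_p\phi(p)^2\Big).
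\end{equation}
The same bound holds for the adjoint $\Gt_t^*+i\beta\theta_t$, with $G_t^*$ on the right-hand side. Indeed $G_t^*\varphi=\varphi G_t^*-[\varphi,G_t^*]$, and the commutator is again a term of the form $X\xi X'$. Taking $\beta=0$ proves \eqref{mult}. The bound in operator norm follows by taking $\phi=1$.

\paragraph{Part 4.} For a random matrix $X$, let $[X]_{p_0}^2=\sup_{\|u\|=1}\E\|w_{p_0}^{-1}Xu\|^2$. Inserting the weights in the trace and using the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
|\E\tr(A'^*XAX')|\le[X]_{p_0}[X']_{q_0}\,\|w_{p_0}A'\|\,\|Aw_{q_0}\| .
\end{equation}
Let $\beta=\Gb_t(p_0)$, so that $|\beta|\le Ce^{-m't}$, and let $w=w_{p_0}$. By \eqref{conv} and the bound on $\WW_t$,
\[
[\beta\theta_t]_{p_0}^2\le C\alpha\kappa^{-1}e^{-2\mb t}.
\]
Next we apply \eqref{key} with $\phi=w^{-1}$, for which $\phi^2*\WW\le Cw^{-1}$. Write $G_t-\beta=\Gt_t+(\Gb_t-\beta)$. The second term is harmless, since $|\Gb_t(p)-\beta|\le Ce^{-m't}|p-p_0|$. For the first we use \eqref{key} once more, with constant $0$ and $\phi=w^{-1/2}$, noting that $w^{-1}*\WW\le Cw^{-1.02}*\WW\le C\kappa^{-0.02}$. This gives
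\[
[\Gt_t-i\beta\theta_t]_{p_0}^2\le C\alpha\kappa^{-0.02}e^{-2\mb t}.
\]
The same two estimates hold at $q_0$ for $\beta'\theta_t$ and $\Gt_t^*+i\beta'\theta_t$, where $\beta'=\Gb_t(q_0)$. By \eqref{CS}, up to the error stated in \eqref{coul}, we may replace $\E\tr(A'^*\Gt_tA\Gt_t^*)$ by
\[
\beta\beta'\,\E\tr(A'^*\theta_tA\theta_t)=\alpha t\,\beta\beta'\langle A',W_tA\rangle .
\]
Finally, the first bound in \eqref{conv} gives $|A(x,y)|\le C\|wA(\cdot,y)\|$, hence $\|A\|_-\le C\|A\|_w$. So $\mathcal A_t$ is also part of the error, by \eqref{annih}.\hfill$\Box$

\end{document}
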